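\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\A{{\bf A}}
\def\k{\mathbf k}
\def\cC{\mathscr{C}}
\def\cD{\mathscr{D}}
\def\cE{\mathscr{E}}
\def\cO{\mathscr{O}}
\def\cR{\mathscr{R}}
\def\cU{\mathscr{U}}
\def\dra{\dashrightarrow}
\def\setminus{\smallsetminus}
\def\RR{\mathsf{R}}
\DeclareMathOperator{\Gr}{\mathsf{Gr}}
\DeclareMathOperator{\LGr}{\mathsf{LGr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{\mathsf S}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{remark}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}

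\begin{document}

\title[Gushel--Mukai fourfolds]{Gushel--Mukai fourfolds: zero-cycles and retract rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth complex Gushel--Mukai fourfold of discriminant $d\equiv 2\pmod 8$ is retract rational, whether or not it has an associated K3 surface. In particular, it is universally $R$-trivial and has an integral decomposition of the diagonal.

These fourfolds fill infinitely many Noether--Lefschetz divisors. Combining our theorem with recent irrationality results, we obtain that the Gushel--Mukai fourfolds which are retract rational but not rational are dense in the moduli space for the Euclidean topology.

The proof compares two degenerate members of a pencil of conic bundle surfaces through the generic point. It also uses a composition law, similar to the chord construction on a cubic, which exists on the fourfold or on its dual.
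\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the rationality problem for Gushel--Mukai (GM) fourfolds, the smooth complex $4$-dimensional intersections of the cone over $\Gr(2,5)$ with a $\P^8$ and a quadric. We show that along infinitely many divisors of their moduli space, these fourfolds are {\em retract rational}: some dense open subset is a retract of an open subset of an affine space.

Debarre and Kuznetsov proved in \cite{DK1} that all smooth GM varieties of dimension $5$ or $6$ are rational, and that the birational type of a GM fourfold depends only on its Lagrangian subspace, taken up to duality. A GM fourfold with an extra Hodge class has a discriminant $d\equiv 0$, $2$, or $4\pmod 8$. Each such $d$ gives one divisor in the period domain when $4\mid d$, and two divisors when $d\equiv2\pmod 8$ (\cite{DIM}). Rationality is known along a few divisors of small discriminant, such as $d=10$ (\cite{DIM}) and $d=20$ (\cite{HS}), and Kuznetsov and Perry conjectured that it requires an associated K3 surface (\cite{KP}). Using the Hodge atoms of \cite{KKPY}, Benedetti, Manivel, and Perrin proved that a very general GM fourfold is irrational (\cite{BMP}). Fay deduced from their work that a very general fourfold of discriminant $d$ is irrational unless $d$ is a sum of two squares (\cite{Fa}).

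These obstructions do not apply to stable or retract rationality. For cubic fourfolds of discriminant not divisible by $4$, Voisin showed that the diagonal has an integral decomposition (\cite{V}; see \cite{Odd} for unirational parametrizations of odd degree of special cubic fourfolds). Such a decomposition is necessary for retract rationality, but it is not sufficient, even for rationally connected varieties (\cite{FL}). Tschinkel and Zhang found smooth cubic threefolds that are stably rational, hence retract rational and irrational, and left open the density of such cubics in moduli (\cite{TZ}). To our knowledge, retract rationality had not been established for any smooth GM fourfold other than those known to be rational.

Our main result is that {\em every smooth complex GM fourfold of discriminant $d\equiv2\pmod8$ is retract rational} (Theorem~\ref{theorem-main}). There is no generality assumption on the fourfold and no condition on the odd prime factors of $d$. It follows that {\em the GM fourfolds which are retract rational and irrational are dense in moduli for the Euclidean topology} (Corollary~\ref{corollary-density}).

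In Section~\ref{section-geometry}, we observe that the condition on $d$ means that the fourfold $X$ has a Hodge class of odd degree against the Schubert class $\sigma_2$. Using the birationalities of \cite{DK1}, we replace $X$ with a period partner or a dual on which there is an algebraic cycle $\gamma$ of odd degree against both $\sigma_2$ and $\sigma_{1,1}$. We then describe the sextic surfaces of class $\sigma_2$ in $X$ and their degenerations into a quartic del Pezzo surface and a quadric.

Section~\ref{section-cycles} contains the central argument. We construct a pencil of sextic surfaces through the generic point $x$ of $X$. On its generic member, the intersection with $\gamma$, corrected by a multiple of $x$, is rationally equivalent to an effective cycle of degree $2$. This cycle traces out a rational curve in the symmetric square $X^{(2)}$. Evaluating it on two degenerate members of the pencil, we find that $x+x_0$ is $R$-equivalent to $2x_0$, where $x_0$ is a complex point (Theorem~\ref{theorem-square}).

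In Section~\ref{section-retract}, we pass from $X^{(2)}$ to $X$. The parity of $\gamma\cdot\sigma_{1,1}$ provides a commutative rational composition law on $X$ (Proposition~\ref{proposition-law}), modeled on the one studied by Manin on cubic hypersurfaces (\cite{Ma}). We use it to join $x$ to $x_0$ by a single rational curve, and then to turn this curve into a retraction.

Appendix~\ref{appendix} collects the facts on $R$-equivalence and symmetric powers that we need. The results on conic bundle surfaces proved there are essentially due to Colliot-Th\'el\`ene and Coray (\cite{CTC}) and to Colliot-Th\'el\`ene and Skorobogatov (\cite{CTSk}).

We do not decide whether our fourfolds are stably rational; over $\C$, this is a strictly stronger property than retract rationality (\cite{GLX}). Our method does not apply to the very general GM fourfold, nor to the very general fourfold of a given discriminant divisible by $4$. In particular, it covers associated K3 surfaces only when their degree is not divisible by $4$.

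\subsection{Notation and conventions}

All fields contain $\C$, varieties are geometrically integral, and GM fourfolds are smooth and defined over $\C$. The space $\P(V)$ parametrizes lines in $V$, and $V_i$ denotes a vector space of dimension $i$. Conics may be singular. For the Lagrangian $A(X)\subset\bigwedge^3V_6$ of a GM fourfold, its EPW sextic $Y_A\subset\P(V_6)$, and the strata $Y_A^\ell$, we follow \cite{DK1}.

Let $Y$ be a projective scheme over a field $\k$. Two points of $Y(\k)$ are {\sf directly $R$-equivalent} if they are the images of $0$ and $1$ by a $\k$-morphism $\P^1\to Y$. The equivalence relation this generates is {\sf $R$-equivalence}, written $\sim$. Any two complex points of a complex Fano manifold are $R$-equivalent.

We write $Y^{(n)}$ for the symmetric power and $Y^{[n]}$ for the Hilbert scheme of $n$ points. The $\k$-points of $Y^{(n)}$ are the effective $0$-cycles of degree $n$ on $Y$, and the symbol $\sim$ between such cycles refers to $R$-equivalence in $Y^{(n)}$. The class of a $0$-cycle $z$ in $\CH_0(Y)$ is $[z]$, and $A_0(Y)\subset\CH_0(Y)$ is the subgroup of classes of degree $0$.

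\section{Conics and surfaces on Gushel--Mukai fourfolds}\label{section-geometry}

\subsection{Odd fourfolds}\label{subsection-odd}

Let $X$ be a GM fourfold with Gushel bundle $\cU_X\subset V_5\otimes\cO_X$. We write $U_y$ for the fiber of $\cU_X$ at $y$ and set
\begin{equation*}
\sigma_{1,1}:=c_2(\cU_X),\qquad \sigma_2:=c_2(V_5/\cU_X),\qquad u:=\sigma_{1,1},\qquad v:=\sigma_2-\sigma_{1,1}.
\end{equation*}
By \cite[Section~5.1]{DIM}, the classes $u$ and $v$ span a primitive sublattice of $H^4(X,\Z)$, with $u^2=v^2=2$ and $u\cdot v=0$. We denote its orthogonal by $\Lambda$. The fourfold $X$ has {\sf discriminant $d$} if $u$ and $v$ lie in a primitive sublattice of rank $3$ and discriminant $d$ which consists of Hodge classes.

\begin{defi}
A GM fourfold is {\sf odd} if it has an integral Hodge class $\gamma$ of degree $4$ such that $\gamma\cdot\sigma_2$ is odd.
\end{defi}

\begin{lemm}\label{lemma-odd}
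A GM fourfold is odd if and only if it has discriminant $d$ for some $d\equiv2\pmod8$.
\end{lemm}

\begin{proof}
A lattice with basis $(u,v,\gamma)$ has discriminant $d=4\gamma^2-2(\gamma\cdot u)^2-2(\gamma\cdot v)^2$. Thus $d\equiv2\pmod4$ if and only if $\gamma\cdot\sigma_2=\gamma\cdot u+\gamma\cdot v$ is odd, and the residue $6$ modulo $8$ does not occur (\cite[Lemma~6.1]{DIM}). It remains to note that a class of odd degree against $\sigma_2$ is not in $\Z u\oplus\Z v$, so that together with $u$ and $v$, it spans a lattice whose saturation has such a basis.
\end{proof}

The period point $\wp(X)\in\cD$ records the Hodge structure on the lattice $H^4(X,\Z)$ together with the ordered pair $(u,v)$. Exchanging $u$ and $v$ defines an involution $r_\cD$ of $\cD$ (\cite[Sections~5.2, 5.3, and~6.1]{DIM}). We will use the following results.
\begin{itemize}
\item The point $\wp(X)$ is the period point of the double EPW sextic of $A(X)$ (\cite[Section~5]{DK2}, \cite{DK3}), and replacing $A(X)$ with $A(X)^\perp$ replaces it with $r_\cD(\wp(X))$ (\cite{O}). These identities, once known for general Lagrangians, hold for all smooth $X$ by continuity.
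\item GM fourfolds which are period partners or duals are birationally isomorphic (\cite[Corollary~4.16 and Theorem~4.20]{DK1}).
\item Integral Hodge classes in $H^4(X,\Z)$ are algebraic (\cite[Corollary~1.2]{P}).
\end{itemize}

\subsection{The choice of a birational model}

Assume that $X$ is ordinary. Then $X=M\cap Q$, where $Q$ is a quadric and the Grassmannian hull $M\subset\Gr(2,V_5)$ is the smooth fivefold of $2$-dimensional subspaces that are isotropic for a skew form $\omega$ of rank $4$. We let $V_1\subset V_5$ be the kernel of $\omega$. Orthogonals of subspaces of $V_5$ are taken with respect to $\omega$.

Consider the first quadric fibration $\rho\colon\P_X(\cU_X)\to\P(V_5)$, whose fibers we view as subschemes of $X$. They are described in \cite[Proposition~4.5]{DK1}. The fiber over a point $L\ne V_1$ is a conic $C_L$ in the plane
\begin{equation*}
\Pi_L:=\{U\mid L\subset U\subset L^\perp\}\subset M,
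\end{equation*}
and it is smooth if and only if $L\notin Y_{A(X)}$. The fiber over $V_1$ is a quadric surface $Q_0\subset\P(V_5/V_1)$, and it is smooth if and only if $V_1\in Y^1_{A(X)}$.

\begin{defi}
A GM fourfold $X$ is {\sf well placed} if it is ordinary, $V_1\in Y_{A(X)}^1$, and no line contained in $Y_{A(X)}$ passes through $V_1$.
\end{defi}

\begin{prop}\label{proposition-model}
Any odd GM fourfold is birationally isomorphic to a well placed GM fourfold which carries an algebraic $2$-cycle $\gamma$ such that $\gamma\cdot\sigma_2$ and $\gamma\cdot\sigma_{1,1}$ are both odd.
\end{prop}

\begin{proof}
Let $X$ be odd. A Hodge class of odd degree against $\sigma_2$ has odd degree against exactly one of $u$ and $v$. Set $A:=A(X)$ in the first case and $A:=A(X)^\perp$ in the second. This Lagrangian contains no decomposable vectors, and a general point $V_5\in Y_{A^\perp}$ defines a smooth ordinary GM fourfold $X'$ with Lagrangian $A$ (\cite[Proposition~3.13 and Theorem~3.16]{DK1}). By the results recalled in Section~\ref{subsection-odd}, $X'$ is birationally isomorphic to $X$ and carries an algebraic cycle $\gamma$ with $\gamma\cdot u$ odd and $\gamma\cdot v$ even.

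The point $V_1$ attached to $X'$ corresponds to $V_5$ under the projective duality between $Y_A$ and $Y_{A^\perp}$ (\cite[Lemma~4.4 and Proposition~B.3]{DK1}), so it is a general point of $Y_A$. It is therefore enough to show that $Y_A$ is not covered by lines.

Suppose there is an irreducible covering family of lines. The sextic $Y_A$ is not a cone, since its dual is not contained in a hyperplane. Hence the general line of the family avoids the finite set $Y_A^{\ge3}$. Away from this set, $Y_A$ is the quotient of a smooth variety by an involution (\cite[Theorem~B.7]{DK1}). Being Gorenstein, it has canonical singularities there. Since $K_{Y_A}$ is trivial, the strict transform of the general line on a resolution has non-negative canonical degree. This is impossible for a covering family of rational curves.
\end{proof}

\subsection{Sextic and quartic surfaces}

From now on in this section, $X$ is well placed and $H$ is its hyperplane class. For $U\in M$ and for a hyperplane $V_4\subset V_5$, we set
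\begin{equation*}
R_U:=\{y\in X\mid U_y\cap U\ne0\}\qquad\text{and}\qquad S_{V_4}:=X\cap\Gr(2,V_4).
\end{equation*}
We give $R_U$ its reduced structure. The scheme $S_{V_4}$ is the zero-locus of a section of $\cU_X^\vee$.

\begin{lemm}\label{lemma-sextic}
Let $U$ be the generic point of $M$. Then $R_U$ is a smooth surface of class $\sigma_2$ over $\C(M)$, with a morphism to $\P(U)$ whose fibers are plane conics. If $\Phi$ is the class of a fiber, we have $K_{R_U}=-H+\Phi$ and $K_{R_U}^2=2$.
\end{lemm}

\begin{proof}
Over $\P(V_5)\setminus\{V_1\}$, the variety of triples $(y,L,U')\in X\times\P(V_5)\times M$ with $L\subset U_y\cap U'$ is a $\P^2$-bundle over an open subset of $\P_X(\cU_X)$, hence is smooth. Its generic fiber over $M$ is $\rho^{-1}(\P(U))$, which is therefore a smooth conic bundle over $\P(U)$. Since $U\notin X$, each non-empty fiber $\P(U\cap U_y)$ of the projection $\rho^{-1}(\P(U))\to X$ is a reduced point. This projection is thus an isomorphism onto $R_U$.

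Let $\xi$ be the pullback by $\rho$ of the hyperplane class. The surface $\rho^{-1}(\P(U))$ is the intersection of three divisors of class $\xi$, and $\xi^3$ pushes forward to $\sigma_2$. The canonical class of $\P_X(\cU_X)$ is $-H-2\xi$, so $K_{R_U}=-H+\Phi$ by adjunction. Finally, $H^2\cdot\sigma_2=6$ and $H\cdot\Phi=2$.
\end{proof}

\begin{lemm}\label{lemma-quartic}
Let $U$ be the generic $2$-dimensional subspace containing $V_1$ and set $S:=S_{U^\perp}$. Then $R_U=S\cup Q_0$ and $S\cap Q_0$ is a smooth conic. Moreover, $S$ is a smooth quartic del Pezzo surface, with a morphism to $\P(U)$ whose fibers are plane conics.
\end{lemm}

\begin{proof}
The space $V_4:=U^\perp$ is the generic hyperplane containing $V_1$, and $\omega\vert_{V_4}$ has kernel $U$. Therefore $N:=M\cap\Gr(2,V_4)$ consists of the $2$-dimensional subspaces of $V_4$ that meet $U$. It is a quadric cone in $\P^4$ whose vertex $[U]$ is not on $X$. In particular, $S\cup Q_0\subset R_U$. Conversely, if $y\in R_U\setminus Q_0$, then $U_y$ contains a line $L\subset U$ other than $V_1$, hence $U_y\subset L^\perp=V_4$.

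The intersection $S\cap Q_0$ is the section of $Q_0$ by the generic plane $\P(V_4/V_1)$, so it is a smooth conic. This plane is contained in $N$, hence $Q$ is transverse to $N$ along the conic and $S$ is smooth there. Away from $Q_0$, the bundle $\cU_X^\vee$ is generated by $(V_5/V_1)^\vee$, and $S$ is smooth by Bertini's theorem. Thus $S$ is a smooth intersection of two quadrics in $\P^4$. The required morphism is $y\mapsto U_y\cap U$; its fibers are cut out by $Q$ on one of the two families of planes of $N$.
\end{proof}

Let $B:=\LGr(2,V_5/V_1)$ be the quadric threefold of isotropic subspaces $V_3\subset V_5$ containing~$V_1$.

\begin{lemm}\label{lemma-dominant}
The map $X\setminus Q_0\to B$ given by $y\mapsto U_y+V_1$ is dominant.
\end{lemm}

\begin{proof}
For $V_3\in B$, the plane $\Gr(2,V_3)$ lies on $M$, so it contains a curve of $X$. It meets $\P(V_5/V_1)$ along the line $\P(V_3/V_1)$. These lines cover $\P(V_5/V_1)$, so a general one is not contained in $Q_0$. For general $V_3$, the curve is therefore not contained in $Q_0$.
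\end{proof}

\section{Zero-cycles of degree 2}\label{section-cycles}

In this section, $X$ is a well placed GM fourfold, $F:=\C(X)$ is its function field, and $x\in X(F)$ is the generic point. We fix a point $x_0\in X(\C)$.

\subsection{A pencil of surfaces through the generic point}

Set $F_1:=\C(X\times Q_0)$ and let $p\in Q_0(F_1)$ be the point given by the second projection. The extension $F_1/F$ is purely transcendental. Over $F_1$, we define
\begin{equation*}
V_3:=U_x+V_1\qquad\text{and}\qquad L:=U_x\cap U_p^\perp.
\end{equation*}
For fixed $x$, the map $p\mapsto L$ is the projection of $Q_0$ from the line $\P(V_3/V_1)$, which is not constant. Hence $L$ is the generic point of $\P(U_x)$.

The subspaces $U$ with $L\subset U\subset V_3$ form a line in $M$. We parametrize it by $t\in\P^1_{F_1}$ in such a way that
\begin{equation*}
U_0=U_x\qquad\text{and}\qquad U_\infty=L+V_1=V_3\cap U_p^\perp.
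\end{equation*}
All the schemes $R_{U_t}$ contain $x$.

By Lemma~\ref{lemma-dominant}, the point $(V_3,p)$ identifies $\k_0:=\C(B\times Q_0)$ with a subfield of $F_1$. This subfield is purely transcendental over $\C$, and $U_\infty$ is defined over it. To control limits at $t=\infty$, we introduce the $\P^2$-bundle over $B$ and the smooth divisor
\begin{equation*}
\widetilde M:=\{(U,V'_3)\in M\times B\mid U\subset V'_3\},\qquad E:=\{(U,V'_3)\in\widetilde M\mid V_1\subset U\}.
\end{equation*}
The projection $\widetilde M\to M$ is birational.

\begin{lemm}\label{lemma-pencil}
The morphism $\P^1_{F_1}\to\widetilde M$ given by $t\mapsto(U_t,V_3)$ sends the generic point to the generic point of $\widetilde M$, and $\infty$ to the generic point of $E$. The resulting embedding $\C(E)\subset F_1$ factors through $\k_0$.
\end{lemm}

\begin{proof}
By Lemma~\ref{lemma-dominant}, $V_3$ is generic in $B$. Every line in the plane $\P(V_3)$ meets $\P(U_x)$, so $U_t$ runs through all of $\Gr(2,V_3)$ as $L$ and $t$ vary. Similarly, $L+V_1$ runs through $\P(V_3/V_1)$. The last assertion holds because $(U_\infty,V_3)$ is defined over $\k_0$.
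\end{proof}

\subsection{Comparison of two special members}

\begin{theo}\label{theorem-square}
Let $X$ be a well placed GM fourfold with an algebraic $2$-cycle $\gamma$ such that $m:=\gamma\cdot\sigma_2$ is odd. Then $x+x_0\sim2x_0$ in $X^{(2)}(F)$.
\end{theo}

\begin{proof}
By property (R1) of Section~\ref{subsection-generalities}, it is enough to prove the relation over $F_1$.

Let $\cR\subset X\times M$ be the closed subset with fibers $R_U$. Over a discrete valuation ring mapping to $M$, one specializes $0$-cycles from the generic fiber of $\cR$ to the special fiber by taking flat closures. This operation preserves degrees and rational equivalence (\cite[Section~20.3]{Fu}) and commutes with extensions of discrete valuation rings, since these are flat. On effective cycles, it agrees with the specialization of points of $X^{(n)}$.

{\em Construction of a rational curve in $X^{(2)}$.} The restriction of the class of $\gamma$ to the surface of Lemma~\ref{lemma-sextic} is represented by a $0$-cycle $z$ of degree $m$, defined over $\C(M)$. By Lemma~\ref{lemma-pencil}, the generic member of the pencil $(R_{U_t})$ is obtained from that surface by extending scalars to $F_1(t)$. It has the rational point $x$. Proposition~\ref{proposition-surfaces}, applied with $g=n=2$, provides an effective cycle $w$ of degree $2$ on it, defined over $F_1(t)$, such that
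\begin{equation}\label{equation-w}
[w]=[z]-(m-2)[x].
\end{equation}
The cycle $w$ defines a morphism $\P^1_{F_1}\to X^{(2)}$. Its values $w_0$ and $w_\infty$ are supported on $R_{U_0}$ and $R_{U_\infty}$ respectively, and
\begin{equation}\label{equation-curve}
w_0\sim w_\infty.
\end{equation}

{\em The member $t=0$.} Let $y$ be a closed point of $R_{U_x}$. Over its residue field, there is a line $L'\subset U_x\cap U_y$, and $L'\ne V_1$ because $x\notin Q_0$. The points $x$ and $y$ both lie on the conic $C_{L'}$, so they are $R$-equivalent over that field (Lemma~\ref{lemma-conics}(a)). By (R2), we get $w_0\sim2x$. Lemma~\ref{lemma-conics}(b), applied to the conic bundle $\rho$ over $\P(V_5)\setminus\{V_1\}$, gives $2x\sim2x_0$. Therefore,
\begin{equation}\label{equation-zero}
w_0\sim2x_0.
\end{equation}

{\em The member $t=\infty$.} By Lemma~\ref{lemma-pencil}, the local ring of $\P^1_{F_1}$ at $\infty$ is an extension of the discrete valuation ring $\cO_{\widetilde M,E}$. The specialization $z_\infty$ of $z$ is therefore defined over $\C(E)$, hence over $\k_0$.

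By Lemma~\ref{lemma-quartic}, we have $R_{U_\infty}=S\cup Q_0$, where $S=S_{U_\infty^\perp}$ is a quartic del Pezzo surface over $\k_0$. Since $U_\infty^\perp=L^\perp$ contains $U_p$ and $U_x$, we have $p\in S(\k_0)$ and $x\in S(F_1)$. The smooth conic $S\cap Q_0$ contains $p$. Over any extension of $\k_0$, the groups $\CH_0(S\cap Q_0)$ and $\CH_0(Q_0)$ are thus both equal to $\Z[p]$, and the exact sequence
\begin{equation*}
\CH_0(S\cap Q_0)\to\CH_0(S)\oplus\CH_0(Q_0)\to\CH_0(S\cup Q_0)\to0
\end{equation*}
of \cite[Example~1.8.1]{Fu} identifies $\CH_0(S\cup Q_0)$ with $\CH_0(S)$.

Proposition~\ref{proposition-surfaces} applies to $S$ with $g=1$. Over $\k_0$ and with $n=1$, it gives a point $s\in S(\k_0)$ such that $[z_\infty]=[s]+(m-1)[p]$.

In $w_\infty$, replace each closed point $y\notin S$ with $\deg(y)\,p$. Since $y$ and $p$ are $R$-equivalent on $Q_0$ over the residue field of $y$, we obtain a cycle $w'\in S^{(2)}(F_1)$ with $w'\sim w_\infty$ in $X^{(2)}$ and $[w']=[w_\infty]$. Specializing \eqref{equation-w}, we find
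\begin{equation*}
[w']=[s]+[x]+(m-1)([p]-[x])=[s]+[x]\qquad\text{in }\CH_0(S_{F_1}),
\end{equation*}
because $m$ is odd and $A_0(S_{F_1})$ is killed by $2$. Proposition~\ref{proposition-surfaces}, now over $F_1$ and with $n=2$, implies $w'\sim s+x$. Finally, $\k_0$ is purely transcendental over $\C$, so $s\sim x_0$ in $X(\k_0)$ by (R1). Hence
\begin{equation}\label{equation-infinity}
w_\infty\sim x+x_0.
\end{equation}
The theorem follows from \eqref{equation-curve}, \eqref{equation-zero}, and \eqref{equation-infinity}.
\end{proof}

\section{Retract rationality}\label{section-retract}

\subsection{A composition law}

Two general points of $X$ lie on a unique surface $S_{V_4}$. If these surfaces have a marked point, the plane through the three points determines a fourth one.

\begin{prop}\label{proposition-law}
Let $X$ be an ordinary GM fourfold with an algebraic $2$-cycle $\gamma$ such that $\gamma\cdot\sigma_{1,1}$ is odd. There are a dense open subset $\Omega\subset X\times X$, disjoint from the diagonal, and a morphism $\Omega\to X$, written $(a,b)\mapsto a*b$, with the following property. For $(a,b)\in\Omega$, the pairs $(b,a)$ and $(a,a*b)$ are in $\Omega$, and
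\begin{equation}\label{equation-law}
a*b=b*a,\qquad a*(a*b)=b.
\end{equation}
\end{prop}

\begin{proof}
For the generic hyperplane $V_4\subset V_5$, the surface $S_{V_4}$ is a smooth intersection of two quadrics in $\P^4$, of class $\sigma_{1,1}$. The cycle $\gamma$ gives it a closed point of odd degree. By the theorems of Springer and Amer--Brumer, two quadratic forms with a common non-trivial zero over an extension of odd degree have one over the base field (\cite{Bru}). There is therefore a section $V_4\mapsto o(V_4)\in S_{V_4}$ over a dense open subset $T\subset\P(V_5^\vee)$, over which we may assume that the surfaces $S_{V_4}$ are smooth.

Consider the pairs $(a,b)$ such that $V_4:=U_a+U_b$ is a point of $T$, and such that $o(V_4)$, $a$, and $b$ span a plane which meets $S_{V_4}$ transversally in four points. They form an open subset of $X\times X$, on which the fourth point $a*b$ is a regular function. Let $\Omega$ be the smaller open subset where
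\begin{equation*}
U_a\cap U_{a*b}=U_b\cap U_{a*b}=0.
\end{equation*}
The four points are the complete intersection of two conics, so no three of them are collinear. The conditions defining $\Omega$ are thus symmetric in $a$, $b$, and $a*b$, which proves the stated property.

It remains to see that $\Omega$ is non-empty. Fix $V_4\in T$ and write $S=S_{V_4}$. A general plane through $o(V_4)$ is transverse to $S$, and the ordered triples of residual points form a family of dimension $4$. Each projection of this family to $S\times S$ is injective, hence dominant. For a general pair $(a,b)\in S\times S$, the line $\langle a,b\rangle$ is not contained in the quadric $M\cap\Gr(2,V_4)$, because $S$ spans $\P^4$. This means $U_a\cap U_b=0$, so a general triple satisfies all the conditions.
\end{proof}

We denote by $X^\circ\subset X$ the dense open image of $\Omega$ by either projection. For $a\in X^\circ(\k)$, the map $b\mapsto a*b$ is a birational involution of $X_\k$.

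\begin{rema}
An unordered general pair $\{a,b\}$ is determined by the point $c=a*b$, a hyperplane $V_4\supset U_c$, and a plane through the line $\langle o(V_4),c\rangle$ in the span of $S_{V_4}$. Under the hypotheses of the proposition, $X^{[2]}$ is therefore birationally isomorphic to $X\times\P^4$, as is the Hilbert square of a cubic fourfold (\cite{GS}).
\end{rema}

\subsection{Chains of rational curves}

The composition law will allow us to merge two rational curves that meet at a point of $X^\circ$. We first need to move the vertices of a chain into that open subset. We do this along the conics $C_L$; the same conics are used in \cite{Z} to construct sprays on general GM fourfolds.

Assume that $X$ is well placed. Let $J$ be the variety of triples $(y,L,\ell)$, where $L\ne V_1$ is a point of $\P(V_5)$, $\ell\subset\Pi_L$ is a line not contained in $C_L$, and $y\in\ell\cap C_L$. It has a regular involution $\iota$, which replaces $y$ with the residual point of $\ell\cap C_L$. Define $\alpha,\beta\colon J\to X$ by
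\begin{equation*}
\alpha(y,L,\ell):=y\qquad\text{and}\qquad\beta:=\alpha\circ\iota.
\end{equation*}
The map $\alpha$ is surjective. It is a composition of open embeddings and projectivizations of vector bundles, since one chooses first $L\in\P(U_y)\setminus\{V_1\}$ and then a point of an open subset of $\P(L^\perp/U_y)$. We set
\begin{equation*}
J_n:=\{(e_1,\dots,e_n)\in J^n\mid\beta(e_i)=\alpha(e_{i+1})\text{ for }1\le i<n\}
\end{equation*}
and let $\alpha_n,\beta_n\colon J_n\to X$ be given by $\alpha(e_1)$ and $\beta(e_n)$. The map $\alpha_n$ is again a surjective composition of open embeddings and projectivizations of vector bundles.

\begin{lemm}\label{lemma-spray}
Let $X$ be well placed and let $y\in X(\k)$. For $n\gg0$, the map $\beta_n\colon\alpha_n^{-1}(y)\to X_\k$ is dominant.
\end{lemm}

\begin{proof}
We may assume that $\k$ is algebraically closed. We first show that for any $a\in X(\k)$, the conic $C_L$ is smooth at $a$ for general $L\subset U_a$.

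If $V_1\subset U_a$, the line $\P(U_a)$ is not contained in $Y_{A(X)}$, so $C_L$ is smooth. If $V_1\not\subset U_a$, the form $\omega$ identifies $V_5/U_a$ with $V_1\oplus U_a^\vee$, and the tangent space of $M$ at $a$ with
\begin{equation*}
(U_a^\vee\otimes V_1)\oplus\Sym^2U_a^\vee\subset\Hom(U_a,V_5/U_a).
\end{equation*}
This space is spanned by maps of rank $1$, and such a map with kernel $L$ is tangent to $\Pi_L$. Since $X$ is smooth, $Q$ is not tangent at $a$ to all the planes $\Pi_L$, which proves the claim.

Let $Z_n$ be the closure of $\beta_n(\alpha_n^{-1}(y))$. It is irreducible, and $Z_{n+1}$ is the closure of $\beta(\alpha^{-1}(Z_n))$. Appending a pair $(e,\iota(e))$ shows $Z_n\subset Z_{n+2}$. For large $n$, the sequence thus alternates between two subvarieties $Z$ and $Z'$.

Let $D$ and $D'$ be the images by $\rho$ of $\P_Z(\cU_X)$ and $\P_{Z'}(\cU_X)$. For a general point $(a,L)$ of $\P_Z(\cU_X)$, the conic $C_L$ is smooth at $a$. The residual points of the lines through $a$ then sweep out a curve in $Z'\cap C_L$, and this curve is not a line through $a$. The same holds with $Z$ and $Z'$ exchanged. It follows that $D=D'$ and that the general fibers of $\P_Z(\cU_X)\to D$ and $\P_{Z'}(\cU_X)\to D$ are curves. Hence $Z$, $Z'$, and $D$ have the same dimension $r$, and $r\ge1$ since $D$ contains a line.

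We cannot have $r=1$, since an irreducible curve contains at most one line. If $r=2$, the surface $D$ has a $2$-dimensional family of lines, so it is a plane and $Z=Z'$ is the dual plane. Then $Z'\cap C_L$ is a line through $a$, a contradiction. If $r=3$, the divisor $Z$ is ample since $\Pic(X_\k)=\Z H$. It meets every conic $C_L$, so $D=\P(V_5)$, again a contradiction. Thus $r=4$.
\end{proof}

\begin{prop}\label{proposition-direct}
Let $X$ be a well placed GM fourfold which satisfies the hypothesis of Proposition~\textup{\ref{proposition-law}}. Any two points of $X^\circ(\k)$ which are $R$-equivalent on $X$ are directly $R$-equivalent on $X$.
\end{prop}

\begin{proof}
Let $y_0,\dots,y_r$ be points of $X(\k)$ with $y_0,y_r\in X^\circ$, and let $\varphi_i\colon\P^1_\k\to X$ be morphisms with $\varphi_i(0)=y_{i-1}$ and $\varphi_i(1)=y_i$.

Take $n$ large and even. The $\k$-points are dense in $\alpha_n^{-1}(y_i)$, so by Lemma~\ref{lemma-spray}, we can choose $\k$-points $\tilde y_i$ in these fibers with $\beta_n(\tilde y_i)\in X^\circ$. For $i\in\{0,r\}$, we choose $\tilde y_i$ of the form $(e,\iota(e),\dots,e,\iota(e))$, so that $\beta_n(\tilde y_i)=y_i$.

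Vector bundles on the semilocal ring of $\P^1_\k$ at $\{0,1\}$ are trivial. In view of the structure of $\alpha_n$, each $\varphi_i$ therefore lifts to a rational map $\P^1\dra J_n$ with values $\tilde y_{i-1}$ at $0$ and $\tilde y_i$ at $1$. Composing with $\beta_n$, we obtain a chain with the same ends. We may thus assume that all the $y_i$ are in $X^\circ$.

By induction, it is now enough to treat the case $r=2$. For $a\in X(\k)$ general, the pairs $(y_0,a)$, $(y_1,a)$, $(y_2,a)$, and $(y_1,y_0*a)$ are in $\Omega$; such a point exists because $X(\C)$ is dense in $X_\k$. The formula
\begin{equation*}
\psi(t):=a*\Bigl(\varphi_2(t)*\bigl(y_1*(\varphi_1(t)*a)\bigr)\Bigr)
\end{equation*}
then defines a morphism in a neighborhood of $\{0,1\}$, which extends to $\P^1$. The relations \eqref{equation-law} give $\psi(0)=a*(y_0*a)=y_0$ and $\psi(1)=a*(y_2*a)=y_2$.
\end{proof}

\subsection{The retraction}

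\begin{theo}\label{theorem-main}
Every smooth complex GM fourfold $X$ of discriminant $d\equiv2\pmod8$ is retract rational. More precisely, there are a rational map $\A^5\dra X$ and an integral hypersurface in $\A^5$, not contained in its indeterminacy locus, which is mapped birationally onto $X$.
\end{theo}

\begin{proof}
The statement is birational. By Lemma~\ref{lemma-odd} and Proposition~\ref{proposition-model}, we may assume that $X$ is well placed and satisfies the hypotheses of Theorem~\ref{theorem-square} and Proposition~\ref{proposition-law}. We keep the notation $F=\C(X)$ and $x\in X(F)$, and we choose a complex point $(x_1,x_0)$ of $\Omega$.

{\em A rational curve from $x_0$ to $x$.} By Theorem~\ref{theorem-square}, we have $x+x_0\sim x_1+x_0$ in $X^{(2)}(F)$. By Lemma~\ref{lemma-hilbert}, the same relation holds in $X^{[2]}(F)$. Both points lie in the open subset $\Omega/\mathfrak S_2\subset X^{[2]}$, on which $*$ induces a morphism to $X$. Property (R3) gives
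\begin{equation*}
x*x_0\sim x_1*x_0\sim x_0.
\end{equation*}
The birational involution $b\mapsto b*x_0$ induces a $\C$-automorphism of $F$ which takes $x*x_0$ to $x$. Hence $x\sim x_0$. By Proposition~\ref{proposition-direct}, there is a morphism $h\colon\P^1_F\to X$ with
\begin{equation*}
h(0)=x_0\qquad\text{and}\qquad h(1)=x.
\end{equation*}

{\em Descent to a rational field.} For a general subspace $V_3\subset V_5$, the line $M\cap\Gr(2,V_3)$ meets $X$ in two distinct points, and a general line $L\subset V_3$ lies in neither of the corresponding subspaces. For general $L\subset V_5$, the projection $X\dra\Gr(2,V_5/L)$ therefore has degree $2$. We can thus write
\begin{equation*}
F=F_0(\theta),\qquad F_0=\C(\A^4),\qquad\theta^2=f\in F_0.
\end{equation*}
Let $\tau$ be the non-trivial automorphism of $F/F_0$ and let $h^\tau$ be the conjugate of $h$. Since $x_0$ is a complex point, we have $h^\tau(0)=x_0$. Consider the morphism
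\begin{equation*}
\A^1_F\longrightarrow X\times X,\qquad \lambda\longmapsto\bigl(h(\tfrac12+\lambda\theta),\ h^\tau(\tfrac12-\lambda\theta)\bigr).
\end{equation*}
It is equivariant for $\tau$ on the source and the exchange of factors on the target. At $\lambda=1/(2\theta)$, it takes the value $(x,x_0)\in\Omega$.

As $*$ is commutative, the composition of this morphism with $*$ descends to a morphism from an open subset of $\A^1_{F_0}$ to $X$. That open subset contains the closed point defined by $4f\lambda^2=1$. This point has residue field $F$ and is mapped to $x*x_0$, which identifies $\Spec(F)$ with the generic point of $X$.

Since $\A^1_{F_0}$ is the generic fiber of a projection $\A^5\to\A^4$, this closed point is the generic point of a hypersurface with the required property. Inverting the birational map from the hypersurface to $X$, we factor the identity of a dense open subset of $X$ through an open subset of $\A^5$.
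\end{proof}

\begin{coro}
Let $X$ be a GM fourfold of discriminant $d\equiv2\pmod8$. For every field $\k\supset\C$, all points of $X(\k)$ are $R$-equivalent and $A_0(X_\k)=0$. In particular, $X$ is $\A^1$-connected and has an integral decomposition of the diagonal.
\end{coro}

\begin{proof}
These properties hold for all smooth projective retract rational complex varieties (\cite[Sections~2.3 and~2.4]{AM}, \cite[Section~1]{CTP}).
\end{proof}

\subsection{Irrationality and density}

There are GM fourfolds of every discriminant $d\ge10$ with $d\equiv2\pmod8$ (\cite[Theorem~8.1]{DIM}). When $d$ is not a sum of two squares, a GM fourfold whose period is very general on one of the divisors of discriminant $d$ is irrational (\cite[Theorem~5.1 and Corollary~5.2]{Fa}). The sums of two squares have density $0$. For $d=42,66,114,\dots$, and for almost all $d\equiv 2\pmod 8$ in the sense of natural density, the very general fourfold of discriminant $d$ is therefore retract rational and irrational.

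\begin{coro}\label{corollary-density}
The GM fourfolds which are retract rational and not rational are dense, for the Euclidean topology, in the moduli space of GM fourfolds.
\end{coro}

\begin{proof}
Let $X$ be any GM fourfold. Its local period map is a submersion (\cite[Theorem~4.4]{DIM}), so the periods of the fourfolds in a small neighborhood of $X$ fill an open subset $\Delta$ of the period domain of $\Lambda$.

There is a vector $w_0\in\Lambda$ with $w_0^2=42$ and $\frac12(u+w_0)\in H^4(X,\Z)$ (\cite[proof of Proposition~6.2]{DIM}). Choose also a class $w_1\in\Lambda\otimes\R$ of type $(2,2)$ on $X$, with $w_1^2=42$. The smooth affine quadric $w^2=42$ has a rational point, so it satisfies weak approximation. It thus has rational points $w$ which are arbitrarily close to $w_1$ and satisfy $w-w_0\in2\Lambda\otimes\Z_{(2)}$.

For $w$ close enough to $w_1$, the hyperplane $w^\perp$ meets $\Delta$. An odd multiple of $\frac12(u+w)$ is integral and has odd degree against $\sigma_2$. The fourfolds with period in $w^\perp\cap\Delta$ are therefore odd, hence retract rational. The saturated lattice containing $u$, $v$, and a multiple of $w$ has discriminant $42$ times a rational square, which is not a sum of two squares. A very general one of these fourfolds is thus irrational.
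\end{proof}

\appendix

\section{$R$-equivalence and symmetric powers}\label{appendix}

\subsection{Generalities}\label{subsection-generalities}

Let $Y$ be a projective $\k$-scheme. We use three standard properties.

(R1) {\em If $\k'/\k$ is a finitely generated purely transcendental extension, the map $Y(\k)/R\to Y(\k')/R$ is bijective.} It is enough to treat $\k'=\k(t)$. For injectivity, specialize $t$ to a general element of $\k$. For surjectivity, a point $y\in Y(\k(t))$ is joined to $y(0)$ by $s\mapsto y(st)$.

(R2) {\em $R$-equivalence of effective $0$-cycles is compatible with sums and with pushforward along a finite extension of $\k$.} For the pushforward, add up the conjugates of a morphism $\P^1\to Y^{(n)}$.

(R3) {\em A birational morphism between smooth projective $\k$-varieties induces a bijection on $R$-equivalence classes} (\cite[Proposition~10]{CTS}). For a smooth quasi-projective $\k$-variety $I$, we may therefore set $\RR(I):=\overline I(\k)/R$, where $\overline I$ is any smooth projective compactification. Resolving indeterminacies, we see that $\RR(I)$ is functorial for all morphisms of such varieties, and that a morphism $I\to Y$ induces a map $\RR(I)\to Y(\k)/R$ compatible with the map on $\k$-points. A dominant morphism $I\to I'$ whose generic fiber is rational over $\k(I')$ induces a bijection $\RR(I)\to\RR(I')$. In particular, $\RR(I)$ is a point when $I$ is $\k$-rational.

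\begin{lemm}\label{lemma-hilbert}
Let $Y$ be a smooth projective $\k$-variety. If $\dim(Y)=2$ or $n\le2$, the Hilbert--Chow morphism induces a bijection $Y^{[n]}(\k)/R\to Y^{(n)}(\k)/R$.
\end{lemm}

\begin{proof}
It is enough to show that over any extension of $\k$, the fiber over a rational point has exactly one $R$-equivalence class. Indeed, points then lift, rational curves lift because their generic points do, and two lifts of the same point are $R$-equivalent.

Up to nilpotents, such a fiber is a product of Weil restrictions of punctual Hilbert schemes, so we need only consider the latter. In length at most $2$, they are projective spaces. In dimension $2$, a general one-parameter subgroup of the diagonal torus joins any rational point to a monomial ideal, which is a complex point. Any two complex points are $R$-equivalent, because the reduced punctual Hilbert scheme is a rational projective variety (\cite{Bri}).
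\end{proof}

\subsection{Conic bundles}

\begin{lemm}\label{lemma-conics}
{\rm(a)} Any two $\k$-points of a plane conic over $\k$ are $R$-equivalent.

{\rm(b)} Let $T$ be a smooth quasi-projective $\k$-rational variety, let $\cC\subset\P_T(\cE)$ be a flat family of plane conics, and let $q\colon\cC\to Y$ be a morphism to a projective scheme. For any $c,c'\in\cC(\k)$, we have $2q(c)\sim2q(c')$ in $Y^{(2)}$.
\end{lemm}

\begin{proof}
(a) A smooth conic with a $\k$-point is isomorphic to $\P^1$. A singular conic has a singular $\k$-point and contains the line joining it to any other $\k$-point.

(b) The lines in the fibers of $\P_T(\cE)$ that are not contained in $\cC$ form a smooth $\k$-rational variety. Intersection with $\cC$ maps this variety to $Y^{(2)}$, and the images of all its $\k$-points are $R$-equivalent by (R3). By (a) and (R2), the image of a line in the plane of the conic through $c$ is $R$-equivalent to $2q(c)$, and likewise for $c'$.
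\end{proof}

In the next statement, surjectivity is a case of the effectivity theorem of \cite{CTC}, and the case $g=n=1$ for surfaces of degree $4$ goes back to \cite{CTSk}. We give a proof along the lines of \cite{CTC}, using the Riemann--Roch theorem on bisections.

\begin{prop}\label{proposition-surfaces}
Let $S\subset\P^N_\k$ be a smooth projective surface with a $\k$-point and a morphism to $\P^1_\k$ whose fibers are plane conics. Let $H$ be the hyperplane class and $\Phi$ the class of a fiber. Assume that for some integer $g\ge1$,
\begin{equation*}
K_S=-H+(g-1)\Phi\qquad\text{and}\qquad K_S^2\ge5-2g.
\end{equation*}
Then $A_0(S)$ is killed by $2$ and, for each $n\ge g$, the map $z\mapsto[z]$ is a bijection from $S^{(n)}(\k)/R$ onto the set of classes of degree $n$ in $\CH_0(S)$.
\end{prop}

\begin{proof}
Fix $o\in S(\k)$. We first prove that for $n\ge g$, addition of $o$ is a bijection
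\begin{equation}\label{equation-stabilization}
S^{(n)}(\k)/R\longrightarrow S^{(n+1)}(\k)/R.
\end{equation}
The class $D:=H+(n-g)\Phi=-K_S+(n-1)\Phi$ is very ample, and the smooth curves in $|D|$ have genus $n$ by adjunction. Since $\chi(\cO_S)=1$ and $(K_S-D)\cdot\Phi<0$, the Riemann--Roch theorem gives
\begin{equation*}
\dim|D|\ge K_S^2+3(n-1)\ge n+2.
\end{equation*}
The curves in $|D|$ through $o$ thus form a projective space of dimension at least $n+1$. By Bertini's theorem, the smooth ones form a dense open subset $T$, and they are geometrically connected.

For $j\in\{n,n+1\}$, let $I_j\to T$ parametrize effective divisors of degree $j$ on these curves, and let $P_j\to T$ be the relative Picard scheme in degree $j$. Both are smooth varieties. Consider the morphisms
\begin{equation*}
S^{[j]}\longleftarrow I_j\longrightarrow P_j.
\end{equation*}
The generic fiber of the second one is a projective space, because $j$ is at least the genus and the curves have the rational point $o$.

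The fibers of the first one are open in linear systems. The sections of $\cO_S(D)$ vanishing at $o$ restrict, on any curve in $T$, to a space of dimension at least $n+1\ge j$. Hence $j$ general points of that curve impose independent conditions on them, and the corresponding fiber has dimension $\dim(T)-j=\dim(I_j)-2j$. The first morphism is therefore dominant with rational generic fiber.

By (R3) and Lemma~\ref{lemma-hilbert}, we obtain bijections
\begin{equation*}
S^{(j)}(\k)/R\longleftarrow\RR(I_j)\longrightarrow\RR(P_j).
\end{equation*}
They commute with addition of $o$, which is an isomorphism $P_n\to P_{n+1}$. This proves that \eqref{equation-stabilization} is bijective.

Let $G$ be the direct limit of the maps \eqref{equation-stabilization}. Addition of cycles makes it a commutative monoid whose neutral element is the class of $o$. For a closed point $y\in S$, Lemma~\ref{lemma-conics}(b) over the residue field of $y$, followed by (R2), gives $2y\sim2\deg(y)\,o$. Hence $G$ is a group killed by $2$.

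The map $z\mapsto[z]-\deg(z)[o]$ is a homomorphism $G\to A_0(S)$. In the other direction, sending a closed point to its class defines a homomorphism from the group of $0$-cycles to $G$. A non-constant rational function on the normalization of a curve in $S$ gives a morphism from $\P^1$ to a symmetric power of $S$, which joins its divisor of zeros to its divisor of poles. This second homomorphism therefore factors through $\CH_0(S)$, and its restriction to $A_0(S)$ is inverse to the first.
\end{proof}

\end{document}
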